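# Totally geodesic submanifolds of Grassmannians and classical symmetric spaces of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Klein classified the totally geodesic submanifolds of the complex quadric, the real Grassmannian of rank two, and determined the maximal ones. We classify the maximal ones in every rank, for all classical symmetric spaces not of group type. With known results, this completes the classification of maximal totally geodesic submanifolds of irreducible symmetric spaces. We also classify all totally geodesic submanifolds of $G_p(\mathbb R^{p+q})$ when $p\le4$, and for every $p$ when $q\ge p(p+1)/2$. Klein's exceptional 2-sphere is the first extremal case of a sharp inequality valid in all ranks.

## 1. Introduction

### Previous results

All totally geodesic submanifolds are known in irreducible symmetric spaces of rank one (Wolf [Wo]) and rank two (Chen–Nagano [CN], corrected and completed by Klein [K1, K2]). To our knowledge, no complete list was available in higher rank; see [KR].

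Maximal totally geodesic submanifolds are known in compact simple Lie groups (Ikawa–Tasaki [IT]) and in exceptional spaces (Kollross–Rodríguez-Vázquez [KR]). The method of [KR] also applies to isometry groups of rank at most eight. The non-semisimple maximal submanifolds were classified by Berndt–Olmos [BO], and the reflective submanifolds by Leung [Le].

Nagatomo [Na] describes totally geodesic immersions into Grassmannians through homogeneous vector bundles. Di Scala–Leistner [DL] classify the connected irreducible subgroups of $SO(2,n)$. Bogachev [Bo] classifies irreducible orthogonal modules under a condition on restricted weights, with applications to $SO(n,3)$.

Maximal *subalgebras* were studied by Dynkin [Dy] and, over $\mathbb R$, by Komrakov [Ko] and others. A maximal subalgebra need not give a maximal submanifold.

### Notation

By duality we work with a Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$ and its involution $\theta$. Complete connected totally geodesic submanifolds through the base point correspond to Lie triple systems $\mathfrak m\subset\mathfrak p$. As in the main theorem of [K1], these are what we classify.

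Call a subalgebra *admissible* if it is $\theta$-stable and has no nonzero ideal contained in $\mathfrak k$. The map
$$\mathfrak m\mapsto\mathfrak h=[\mathfrak m,\mathfrak m]\oplus\mathfrak m$$
is the usual inclusion-preserving bijection from Lie triple systems to admissible subalgebras. Such an $\mathfrak h$ is reductive, with centre in $\mathfrak m$. *Maximal* means maximal among proper admissible subalgebras. By the Karpelevich–Mostow theorem, every semisimple subalgebra without compact ideals is conjugate to an admissible one [On].

Up to isomorphism, the absolutely simple classical algebras of real rank at least two are
$$\begin{gathered}\mathfrak{sl}_n\mathbb R\ (n=3\text{ or }n\ge5),\quad \mathfrak{sl}_n\mathbb H,\ \mathfrak{sp}_{2n}\mathbb R\ (n\ge3),\quad \mathfrak{so}^*(2n)\ (n\ge5),\\ \mathfrak{so}(p,q),\ \mathfrak{su}(p,q)\ (2\le p\le q,\ q\ge3),\quad \mathfrak{sp}(p,q)\ (2\le p\le q).\end{gathered}\tag{1}$$
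Let $V$ be the natural module of $\mathfrak g_{\mathbb C}$. The subscript of $\mathfrak{sp}_n$ is the dimension of its natural module.

### Maximal submanifolds

**Theorem A.** *Let $\mathfrak g$ be in (1). A proper admissible subalgebra $\mathfrak h$ is maximal if and only if it has one of the following types.*

**(R)** *It is in Table 1, embedded in the usual way as the fixed algebra of an involution commuting with $\theta$, with compact ideals deleted.*

**(T)** *It is in Table 2 and acts on $V$ by a tensor product of natural modules.*

**(S)** *The algebra $\mathfrak h_{\mathbb C}$ is simple and irreducible on $V$. If $\mathfrak g_{\mathbb C}=\mathfrak{sl}(V)$, the $\mathfrak h$-module $V$ is not self-dual. Moreover, one of the following holds:*

- *$(\mathfrak h_{\mathbb C},V)$ is not among Dynkin's exceptions (D1)–(D3), listed in §2;*
- *$\mathfrak h$ is $\mathfrak{so}(1,11)$, $\mathfrak{so}(3,9)$ or $\mathfrak{so}(5,7)$ acting on $\Lambda^4\mathbb R^{12}$. Here $\mathfrak g$ is $\mathfrak{so}(165,330)$, $\mathfrak{so}(234,261)$ or $\mathfrak{so}(245,250)$, respectively.*

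**Table 1.** Here $a+b=n$ with $a,b\ge1$, and $(p,q)=(p_1,q_1)+(p_2,q_2)$. For each $i$, either $p_iq_i\ne0$ or $p_i+q_i=1$. An entry occurs when its indices make sense.

| $\mathfrak g$ | $\mathfrak h$ |
|---|---|
| $\mathfrak{sl}_n\mathbb R$ | $\mathbb R+\mathfrak{sl}_a\mathbb R+\mathfrak{sl}_b\mathbb R$; $\mathfrak{sl}_{n/2}\mathbb C$; $\mathfrak{so}(a,b)$; $\mathfrak{sp}_n\mathbb R$ |
| $\mathfrak{sl}_n\mathbb H$ | $\mathbb R+\mathfrak{sl}_a\mathbb H+\mathfrak{sl}_b\mathbb H$; $\mathfrak{sl}_n\mathbb C$; $\mathfrak{sp}(a,b)$; $\mathfrak{so}^*(2n)$ |
| $\mathfrak{so}(p,q)$ | $\mathfrak{so}(p_1,q_1)+\mathfrak{so}(p_2,q_2)$; $\mathfrak{su}(\frac p2,\frac q2)$ unless $p=q=4$; if $p=q$: $\mathfrak{gl}_p\mathbb R$, $\mathfrak{so}_p\mathbb C$ |
| $\mathfrak{su}(p,q)$ | $\mathfrak{su}(p_1,q_1)+\mathfrak{su}(p_2,q_2)$; $\mathfrak{so}(p,q)$; $\mathfrak{sp}(\frac p2,\frac q2)$; if $p=q$: $\mathbb R+\mathfrak{sl}_p\mathbb C$, $\mathfrak{so}^*(2p)$, $\mathfrak{sp}_{2p}\mathbb R$ |
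| $\mathfrak{sp}(p,q)$ | $\mathfrak{sp}(p_1,q_1)+\mathfrak{sp}(p_2,q_2)$; $\mathfrak{su}(p,q)$; if $p=q$: $\mathbb R+\mathfrak{sl}_p\mathbb H$, $\mathfrak{sp}_{2p}\mathbb C$ |
| $\mathfrak{sp}_{2n}\mathbb R$ | $\mathfrak{sp}_{2a}\mathbb R+\mathfrak{sp}_{2b}\mathbb R$; $\mathfrak{su}(a,b)$; $\mathfrak{gl}_n\mathbb R$; $\mathfrak{sp}_n\mathbb C$ |
| $\mathfrak{so}^*(2n)$ | $\mathfrak{so}^*(2a)+\mathfrak{so}^*(2b)$; $\mathfrak{su}(a,b)$; $\mathbb R+\mathfrak{sl}_{n/2}\mathbb H$; $\mathfrak{so}_n\mathbb C$ |

**Table 2.** Put $u=ac+bd$ and $v=ad+bc$. Each displayed summand must be a noncompact simple real algebra, except that $\mathfrak{so}(2,2)+\mathfrak{sp}_2\mathbb R\subset\mathfrak{sp}_8\mathbb R$ is also allowed. A complex algebra with natural module $U$ acts on $U\otimes\bar U$, or on $U\otimes\bar U^*$ in the row $\mathfrak{su}(p,q)$.

| $\mathfrak g$ | $\mathfrak h$ |
|---|---|
| $\mathfrak{sl}_n\mathbb R$ | $\mathfrak{sl}_a\mathbb R+\mathfrak{sl}_b\mathbb R$ $(n=ab)$; $\mathfrak{sl}_a\mathbb H+\mathfrak{sl}_b\mathbb H$ $(n=4ab)$; $\mathfrak{sl}_a\mathbb C$ $(n=a^2)$ |
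| $\mathfrak{sl}_n\mathbb H$ | $\mathfrak{sl}_a\mathbb R+\mathfrak{sl}_b\mathbb H$ $(n=ab)$ |
| $\mathfrak{so}(p,q)$ | $\mathfrak{so}(a,b)+\mathfrak{so}(c,d)$ $(\{p,q\}=\{u,v\})$; $\mathfrak{sp}(a,b)+\mathfrak{sp}(c,d)$ $(\{p,q\}=\{4u,4v\})$; $\mathfrak{sp}_{2a}\mathbb R+\mathfrak{sp}_{2b}\mathbb R$ and $\mathfrak{so}^*(2a)+\mathfrak{so}^*(2b)$ $(p=q=2ab)$; $\mathfrak{so}_a\mathbb C$ and $\mathfrak{sp}_a\mathbb C$ $(p=\binom a2,\ q=\binom{a+1}2)$ |
| $\mathfrak{su}(p,q)$ | $\mathfrak{su}(a,b)+\mathfrak{su}(c,d)$ $(\{p,q\}=\{u,v\})$; $\mathfrak{sl}_a\mathbb C$ $(p=\binom a2,\ q=\binom{a+1}2)$ |
| $\mathfrak{sp}(p,q)$ | $\mathfrak{so}(a,b)+\mathfrak{sp}(c,d)$ $(\{p,q\}=\{u,v\})$; $\mathfrak{sp}_{2a}\mathbb R+\mathfrak{so}^*(2b)$ $(p=q=ab)$ |
| $\mathfrak{sp}_{2n}\mathbb R$ | $\mathfrak{so}(a,b)+\mathfrak{sp}_{2c}\mathbb R$ $(n=(a+b)c)$; $\mathfrak{sp}(a,b)+\mathfrak{so}^*(2c)$ $(n=2(a+b)c)$ |
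| $\mathfrak{so}^*(2n)$ | $\mathfrak{so}(a,b)+\mathfrak{so}^*(2c)$ $(n=(a+b)c)$; $\mathfrak{sp}(a,b)+\mathfrak{sp}_{2c}\mathbb R$ $(n=2(a+b)c)$ |

As in Dynkin's theorem, type (S) is indexed by highest weights. The ambient algebra is determined by the reality type and invariant forms of the module [On]. The spaces in (1) are all the irreducible ones not covered by [Wo, IT, KR].

### All submanifolds of real Grassmannians

For $G_p(\mathbb R^{p+q})$, oriented or not, take $\mathfrak g=\mathfrak{so}(p,q)$ acting on $E=\mathbb R^{p+q}$. Grade $E$ by $S=\operatorname{diag}(1_p,-1_q)$. Then $\mathfrak p$ consists of the symmetric matrices anticommuting with $S$.

Call an admissible $\mathfrak h\ne0$ a *block* of signature $(p,q)$ if $E$ has no proper nonzero subspace invariant under both $\mathfrak h$ and $S$. The *standard* blocks are $\mathfrak{so}(p,q)$, $\mathfrak{su}(p/2,q/2)$ and $\mathfrak{sp}(p/4,q/4)$. They correspond to real, complex and quaternionic Grassmannians.

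A routine reduction (§5) shows that the admissible subalgebras are exactly those obtained by the following *gluing*.

1. Choose blocks $\mathfrak h_j$ on mutually orthogonal graded subspaces of $E$, and act trivially on the complement.
2. Partition their simple ideals into classes of isomorphic ideals, with at most one ideal from each block in a class. Replace each class by a diagonal, using $\theta$-equivariant isomorphisms.
3. Add a subspace of the sum of the centres that projects onto each centre.

The problem is thus to find the blocks of given signature. The *double* of an admissible $\mathfrak h\subset\mathfrak{gl}_p\mathbb R$ is its action on $\mathbb R^p\oplus(\mathbb R^p)^*$, of signature $(p,p)$.

**Theorem B.** *Let $1\le p\le q$.*

1. *A nonstandard block satisfies $q\le p(p+1)/2$. For each $p\ge2$, exactly one nonstandard block attains equality, up to congruence: $\mathfrak{so}(1,p)$ acting on the traceless symmetric square $S^2_0\mathbb R^{1,p}$.*
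2. *The nonstandard blocks with $p\le4$ are exactly those in Table 3. Each entry is unique up to congruence and reversal of the grading.*

**Table 3.**

| $(p,q)$ | Nonstandard blocks |
|---|---|
| $(2,2)$ | the double of $\mathfrak{gl}_2\mathbb R$ |
| $(2,3)$ | $\mathfrak{so}(1,2)$ on $S^2_0\mathbb R^{1,2}$ |
| $(3,3)$ | $\mathfrak{so}_3\mathbb C$ on $\mathbb C^3$; the doubles of $\mathfrak{sl}_3\mathbb R$, $\mathfrak{gl}_3\mathbb R$, $\mathbb R+\mathfrak{so}(1,2)$ |
| $(3,4)$ | $\mathfrak g_{2(2)}$ on $\mathbb R^7$; $\mathfrak{sl}_2\mathbb R$ on $S^6\mathbb R^2$ |
| $(3,5)$ | $\mathfrak{sl}_3\mathbb R$, adjoint |
| $(3,6)$ | $\mathfrak{so}(1,3)$ on $S^2_0\mathbb R^{1,3}$ |
| $(4,4)$, irreducible | $\mathfrak{so}(3,4)$, spin; $\mathfrak{su}(1,2)$, adjoint; $\mathfrak{sl}_2\mathbb R+\mathfrak{sp}_4\mathbb R$ on $\mathbb R^2\otimes\mathbb R^4$; $\mathfrak{sl}_2\mathbb R+\mathfrak{sl}_2\mathbb R$ on $\mathbb R^2\otimes S^3\mathbb R^2$; $\mathfrak{so}_4\mathbb C$ and its subalgebra $\mathfrak{sl}_2\mathbb C+\mathfrak{sl}_2\mathbb R$ on $\mathbb C^4$ |
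| $(4,4)$, doubles | of $\mathbb R+\mathfrak{so}(1,3)$ and $\mathbb R+\mathfrak{so}(2,2)$; of $\mathfrak s$ and $\mathbb R+\mathfrak s$ for $\mathfrak s=\mathfrak{sl}_4\mathbb R$, $\mathfrak{sp}_4\mathbb R$, $\mathfrak{sl}_2\mathbb C$ on $\mathbb C^2$, $\mathfrak{sl}_2\mathbb R$ on $S^3\mathbb R^2$ |
| $(4,5)$ | $\mathfrak{sl}_2\mathbb R$ on $S^8\mathbb R^2$; $\mathfrak{so}(1,2)+\mathfrak{so}(1,2)$ on $\mathbb R^{1,2}\otimes\mathbb R^{1,2}$ |
| $(4,6)$ | $\mathfrak{so}(1,4)$ and $\mathfrak{so}(2,3)$, adjoint |
| $(4,8)$ | $\mathfrak{su}(1,2)$ on $S^2\mathbb C^{1,2}$ |
| $(4,10)$ | $\mathfrak{so}(1,4)$ on $S^2_0\mathbb R^{1,4}$ |

With gluing, this lists **all** totally geodesic submanifolds of the real Grassmannians of rank at most four. For $p\ge5$ and $q\ge p(p+1)/2$, the classification is inductive: it lists the blocks of signature $(p,q)$, and everything else is glued from blocks of smaller Grassmannians. We do not tabulate the nonmaximal blocks with $5\le p\le q<p(p+1)/2$.

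For $p=2$ we recover Klein's list:

- Single standard blocks give his types G1, P1, P2 and I1.
- The first two rows of Table 3 give G3 and A.
- Gluing two blocks $\mathfrak{so}(1,k_j)$ gives G2, I2 and the remaining geodesics.

The extremal block corresponds to the Gauss map $[x]\mapsto\{xy^T+yx^T:y\perp x\}$ of the Veronese embedding of $\mathbb RP^p$. Bounds of quadratic order are familiar from eigenspace estimates such as [GS]. What is new in part 1 is the exact bound and its equality case.

## 2. Preliminaries

Realize $\mathfrak g$ in $A=M_n(\mathbb D)$, where $\mathbb D=\mathbb R,\mathbb C$ or $\mathbb H$, with $\theta X=-X^*$. Unless $\mathfrak g$ is $\mathfrak{sl}_n\mathbb R$ or $\mathfrak{sl}_n\mathbb H$, its defining form has a unitary matrix $S$ with $S^2=\pm1$, and
$$\mathfrak p=\{X:X^*=X,\ XS=-SX\}.$$
Extend $\theta$ complex linearly. It is the restriction of an automorphism of $\mathfrak{sl}(V)$, also written $\theta$, which is $\operatorname{Ad}S$ when $S$ is present.

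**Lemma 1.** *If an admissible $\mathfrak h$ is reducible on $V$, it commutes with a noncentral unitary $z\in A$ such that $z^2=\pm1$ and, when $S$ is present, $zS=\pm Sz$. For $\mathbb D=\mathbb C$ we may take $z^2=1$. The size restrictions in (1) are not needed.*

*Proof.* The module $V$ is completely reducible, so the commutant of $\mathfrak m$ in $A$ is larger than the centre. This commutant is stable under the commuting involutions $*$ and $\operatorname{Ad}S$. Choose a noncentral joint eigenvector $w$.

If $w^*w$ is scalar, rescale $w$ to get $z$. Otherwise take $z=1-2e$, where $e$ is a nontrivial spectral projection of $w^*w$. Over $\mathbb C$, multiply by $i$ if necessary. ∎

**Lemma 2.** *Let $\mathfrak h\ne\mathfrak g$ be admissible and irreducible on $V$. Then $\mathfrak h$ is maximal if and only if no $\theta$-stable complex subalgebra lies strictly between $\mathfrak h_{\mathbb C}$ and $\mathfrak g_{\mathbb C}$.*

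*Proof.* Sufficiency is clear. Conversely, let $\mathfrak e$ be such a subalgebra. Both $\mathfrak h_{\mathbb C}$ and $\mathfrak e$ are irreducible and traceless, hence semisimple.

Choose a compact form of $\mathfrak e$ containing $[\mathfrak m,\mathfrak m]+i\mathfrak m$. It preserves a Hermitian inner product on $V$. By Schur's lemma this is proportional to the one preserved by $\mathfrak k+i\mathfrak p$. So $\mathfrak e$ is stable under conjugation with respect to $\mathfrak k+i\mathfrak p$. Being $\theta$-stable, it is the complexification of $\mathfrak e\cap\mathfrak g$.

An ideal of $\mathfrak e\cap\mathfrak g$ contained in $\mathfrak k$ commutes with $\mathfrak m$, so it vanishes by Schur's lemma. Thus $\mathfrak e\cap\mathfrak g$ is admissible, and $\mathfrak h$ is not maximal. ∎

**Dynkin's theorem** ([Dy, Theorem 1.5 and Tables 1, 5]). *Let $\mathfrak s\subset\mathfrak{sl}(V)$ be complex simple and irreducible. Let $\mathfrak{cl}(V)$ be $\mathfrak{so}(V)$, $\mathfrak{sp}(V)$ or $\mathfrak{sl}(V)$, according as $V$ is orthogonal, symplectic or not self-dual. A subalgebra $\mathfrak e$ with $\mathfrak s\subsetneq\mathfrak e\subsetneq\mathfrak{cl}(V)$ exists exactly in the following cases, up to automorphisms. A choice of $\mathfrak e$ is indicated.*

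**(D1)** $V=\Lambda^kW$ and $\mathfrak e=\mathfrak{sl}(W)$, where $(\mathfrak s,W;k)$ is one of:

- $(\mathfrak{sl}_r,\Lambda^2\mathbb C^r;2)$ with $r\ge5$, or $(\mathfrak{sl}_r,S^2\mathbb C^r;2)$ with $r\ge3$;
- $(\mathfrak{so}_{10},\mathbb C^{16};3)$ or $(\mathfrak e_6,\mathbb C^{27};2,4)$.

**(D2)** $V$ is the primitive part $\Lambda^k_0W$ and $\mathfrak e=\mathfrak{sp}(W)$, where $(\mathfrak s,W;k)$ is one of:

- $(\mathfrak{sl}_6,\Lambda^3\mathbb C^6;2)$ or $(\mathfrak{sp}_6,\Lambda^3_0\mathbb C^6;2,3)$;
- $(\mathfrak{so}_{12},\mathbb C^{32};2,3)$ or $(\mathfrak e_7,\mathbb C^{56};2,3,4,5)$.

**(D3)** The inclusion $\mathfrak s\subset\mathfrak e$ is one of:

- $\mathfrak{sl}_2\subset\mathfrak g_2$ on $\mathbb C^7$;
- $\mathfrak g_2\subset\mathfrak{so}_7$ on $S^k_0\mathbb C^7$, with $k\ge2$;
- $\mathfrak{so}_9\subset\mathfrak{so}_{16}$ on $\mathbb C^{128}$;
- $\mathfrak{so}_{4r-1}\subset\mathfrak{so}_{4r}$ on the $k$-th Cartan power of the spin module, with $r\ge2$, $k\ge1$ and $(r,k)\ne(2,1)$.

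*For $\mathfrak{so}_{12}$ on $\Lambda^2_0\mathbb C^{32}=\Lambda^4\mathbb C^{12}$, every intermediate algebra is $\mathfrak{sp}(W)$ for a half-spin module $W$.*

The special role of $\mathfrak{so}_{12}\subset\mathfrak{so}_{495}$ is known from the theory of primitive subalgebras; see [AFG].

## 3. Proof of Theorem A

### 3.1. Reducible or self-dual subalgebras

Let $\mathfrak h$ be maximal and reducible on $V$. For $z$ as in Lemma 1, $\tau=\operatorname{Ad}z$ is a nontrivial involution of $\mathfrak g$ commuting with $\theta$. Since $\mathfrak p$ generates $\mathfrak g$, we have $\mathfrak p^\tau\ne\mathfrak p$. Hence $\mathfrak m=\mathfrak p^\tau$.

For $\mathfrak{sl}_n\mathbb R$ and $\mathfrak{sl}_n\mathbb H$, the element $z$ defines a splitting or a complex structure. This gives the first two entries of their rows in Table 1. For the other algebras there are four possibilities:

| | $zS=Sz$ | $zS=-Sz$ |
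|---|---|---|
| $z^2=1$ | orthogonal splitting $E_1\oplus E_2$ | splitting into two isotropic subspaces |
| $z^2=-1$ | unitary centralizer | complex orthogonal or symplectic centralizer |

These give entries of Table 1, apart from two cases that are not maximal.

- In $\mathfrak{so}(p,q)$, $\mathfrak{su}(p,q)$ or $\mathfrak{sp}(p,q)$, a summand $E_i$ may be definite of dimension at least two. Replacing it by a line in it enlarges $\mathfrak m$.
- For $\mathfrak{su}(2,2)\subset\mathfrak{so}(4,4)$, the spin representation gives $\mathfrak{su}(2,2)\cong\mathfrak{so}(2,4)\subset\mathfrak{so}(3,4)\subset\mathfrak{so}(4,4)$.

Next let $\mathfrak h$ be maximal and irreducible, with $\mathfrak g_{\mathbb C}=\mathfrak{sl}(V)$ and $V$ self-dual. The invariant bilinear form is unique up to scale, so its orthogonal or symplectic algebra is $\theta$-stable. By Lemma 2 this algebra is $\mathfrak h_{\mathbb C}$. Its noncompact real forms in $\mathfrak g$ are the remaining entries of Table 1.

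### 3.2. Type (R) is maximal

Write $\mathfrak g=\mathfrak l\oplus\mathfrak v$ for the eigenspaces of the involution, and $\mathfrak l=\mathfrak h\oplus\mathfrak c$ with $\mathfrak c\subset\mathfrak k$ an ideal. It suffices to prove:
$$\mathfrak v\text{ has no proper nonzero }\theta\text{-stable }\mathfrak h\text{-submodule.}\tag{2}$$
Indeed, a Lie triple system $\mathfrak m'\supsetneq\mathfrak m$ meets $\mathfrak v$ nontrivially. Then (2) gives $\mathfrak h'\supset\mathfrak v$, so $\mathfrak m'=\mathfrak p$.

If $\mathfrak c=0$, pass to the compact form $\mathfrak k+i\mathfrak p$. Then (2) follows from the irreducibility of the isotropy representation of a symmetric pair with simple compact Lie algebra.

The entries with $\mathfrak c\ne0$ are the following.

| $\mathfrak h$ | $\mathfrak v$ |
|---|---|
| $\mathfrak{sl}_k\mathbb C$ in $\mathfrak{sl}_{2k}\mathbb R$ or $\mathfrak{sl}_k\mathbb H$, $k\ge3$ | $\mathbb C^k\otimes(\overline{\mathbb C^k})^*$ |
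| $\mathfrak{su}(a,b)$, $a+b\ge3$, in orthogonal or symplectic type | $\Lambda^2\mathbb C^{a,b}$ or $S^2\mathbb C^{a,b}$, respectively |
| a sum in $\mathfrak{su}(p,q)$ | $E_1^*\otimes E_2$, with some $\dim E_i\ge3$ |
| $\mathfrak{sp}(p-1,q)$, $\mathfrak{sp}(p,q-1)$, $\mathfrak{so}^*(2n-2)$ | the natural quaternionic module |
| $\mathfrak{sl}_2\mathbb R+\mathfrak{so}^*(2n-4)$ | $\mathbb R^2\otimes\mathbb H^{n-2}$ |
| $\mathbb R+\mathfrak{sl}_{n-1}\mathbb H$ | $\mathbb H^{n-1}\oplus(\mathbb H^{n-1})^*$ |

In the last row the two summands are irreducible, inequivalent and exchanged by $\theta$.

In the other rows $\mathfrak v$ is an irreducible complex module, so it is irreducible over $\mathbb R$ unless it has real type. Rows four and five have quaternionic type. The modules in the first three rows are not self-conjugate, except for $\Lambda^2\mathbb C^{1,3}$ and $\Lambda^2\mathbb C^{2,2}$. The former is quaternionic, and the latter belongs to the excluded case in $\mathfrak{so}(4,4)$. This proves (2).

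From now on $\mathfrak h$ is irreducible on $V$, and $\mathfrak g_{\mathbb C}=\mathfrak{cl}(V)$ for this module.

### 3.3. Tensor products

Suppose $\mathfrak h$ is maximal and $\mathfrak h_{\mathbb C}$ is not simple. Write $\mathfrak h_{\mathbb C}=\mathfrak a\oplus\mathfrak b$. If $\mathfrak h$ is not simple, use any splitting into two nonzero real ideals. If it is simple, use the two simple ideals of $\mathfrak h_{\mathbb C}$, which $\theta$ exchanges.

Then $V=U\otimes W$. The sum $\mathfrak{sl}(U)+\mathfrak{sl}(W)$ of the centralizers of $\mathfrak b$ and $\mathfrak a$ in $\mathfrak{sl}(V)$ is $\theta$-stable. Its intersection with $\mathfrak g_{\mathbb C}$ is proper, so by Lemma 2 it equals $\mathfrak h_{\mathbb C}$. Invariant bilinear forms on $V$ factor as tensor products. Thus either $\mathfrak a,\mathfrak b$ are both full special linear algebras, or each is a full orthogonal or symplectic algebra.

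If both ideals are defined over $\mathbb R$, the invariant real, quaternionic or Hermitian structure also factors, by Schur's lemma. Symmetry signs multiply, as do the signs distinguishing real and quaternionic structures. Signatures $(a,b)$ and $(c,d)$ give $(u,v)$. This yields the two-summand entries of Table 2.

If the ideals are exchanged, the condition $\bar V\cong V$ or $\bar V\cong V^*$ gives the complex entries. When $S$ is present it is, up to sign, the flip of the factors. This gives the stated signatures.

The only possible nonsimple real summand without compact ideals is $\mathfrak{so}(2,2)$. If it occurs, apply the same argument to the splitting $\mathfrak{sl}_2\mathbb R+(\mathfrak{sl}_2\mathbb R+\mathfrak h_2)$. The second summand must complexify to a full classical algebra, hence to $\mathfrak{so}_4$. This leaves only the stated subalgebra of $\mathfrak{sp}_8\mathbb R$.

Conversely, let $\mathfrak h$ be in Table 2. In the special linear case, $\mathfrak g_{\mathbb C}/\mathfrak h_{\mathbb C}\cong\mathfrak a\otimes\mathfrak b$ is irreducible, so $\mathfrak h$ is maximal. Otherwise
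$$\mathfrak g_{\mathbb C}=\mathfrak h_{\mathbb C}\oplus P\oplus Q,\qquad P=\mathfrak a\otimes W_0,\quad Q=U_0\otimes\mathfrak b,$$
where $U_0,W_0$ are the traceless endomorphisms that are self-adjoint for the bilinear forms. The module $U_0$ is zero if $\dim U=2$ and irreducible otherwise; likewise for $W_0$.

Each of $P,Q$ is zero, irreducible, or a sum of two inequivalent irreducibles exchanged by $\theta$. The last case arises from a summand $\mathfrak{so}(1,3)$. Moreover, $P$ and $Q$ have no common constituent. So a larger $\theta$-stable subalgebra contains a nonzero one of them, say $P$.

If $Q=0$ we are done. Otherwise $\dim U,\dim W\ge3$. Choose $x\in\mathfrak a$ with $x^2$ nonscalar, and noncommuting $s,t\in W_0$. Then
$$[x\otimes s,x\otimes t]=x^2\otimes[s,t]$$
has a nonzero $Q$-component. The subalgebra is therefore $\mathfrak g_{\mathbb C}$.

### 3.4. Simple subalgebras

Let $\mathfrak h_{\mathbb C}$ be simple. Outside (D1)–(D3), Dynkin's theorem gives maximality. In those cases we must decide whether an intermediate algebra $\mathfrak e$ is $\theta$-stable.

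Suppose $\varphi\in\operatorname{Aut}\mathfrak{sl}(V)$ agrees with $\theta$ on $\mathfrak h$, and is inner if $V$ is self-dual. Then $\varphi=\theta$. Indeed, an inner automorphism fixing $\mathfrak h$ pointwise is trivial by Schur's lemma, and an outer one would make $V$ self-dual. So it suffices to find such a $\varphi$ preserving $\mathfrak e$.

If $\theta$ is inner on $\mathfrak h_{\mathbb C}$, take conjugation by the corresponding element of the connected group of $\mathfrak h_{\mathbb C}$. The outer cases are as follows.

- **(D1).** Up to an inner automorphism, $\theta|_{\mathfrak h_{\mathbb C}}$ is the Chevalley involution. In a basis of $W$ orthonormal for the contravariant form, this is $X\mapsto-X^T$. Negative transpose on $\Lambda^kW$ extends it and preserves $\mathfrak{sl}(W)$.
- **$\mathfrak{sl}_6$ in (D2).** The module $W$ is isomorphic to its $\theta$-twist. An intertwiner can be scaled to lie in $Sp(W)$, and it provides $\varphi$.
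- **$\mathfrak{so}_{12}$ with $k=3$.** The module $V$ has the central character of a half-spin module. It is not isomorphic to its outer twist, so this case does not occur.
- **$\mathfrak{so}_{12}$ with $k=2$.** Here $\mathfrak h=\mathfrak{so}(a,12-a)$ with $a$ odd. If $\theta$ preserved an intermediate $\mathfrak{sp}(W)$, it would be inner on it, and $W$ would be isomorphic to its twist. But $\theta$ exchanges the half-spin modules. So $\mathfrak h$ is maximal.

In the last case, counting basis vectors of $\Lambda^4\mathbb R^{a,12-a}$ gives the stated signatures. This proves Theorem A. ∎

## 4. Modules of unbalanced signature

Let $\mathfrak h\subset\mathfrak{su}(p,q)$ be admissible and irreducible on $V=\mathbb C^{p,q}$, with $1\le p<q$. Then $\mathfrak h$ is semisimple, and $S$ is determined up to sign by $SXS=\theta X$. Write $V^\pm$ for its eigenspaces, with $\dim V^+=p$, and put $N=p+q$.

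Call $V$ *thin* if $p\le4$ or $q\ge p(p+1)/2$. The second condition says $N\ge p(p+3)/2$.

**Proposition 3.** *Up to automorphisms of $\mathfrak h$, a thin module is one of the following.*

1. *The natural module of $\mathfrak{so}(p,q)$, $\mathfrak{su}(p,q)$ or $\mathfrak{sp}(p/2,q/2)$.*
2. *The complexification of $S^2_0\mathbb R^{1,p}$, or of an entry of Table 3 with $p<q$ and $(p,q)\ne(4,8)$.*
3. *The module $S^2\mathbb C^{1,p}$ of $\mathfrak{su}(1,p)$, with $p\ge2$ and $q=p(p+1)/2+1$.*
4. *One of the following:*
   - *signature $(3,6)$: $\mathfrak{sl}_3\mathbb C$ on $\mathbb C^3\otimes(\overline{\mathbb C^3})^*$;*
   - *signature $(4,5)$: $\mathfrak{su}(1,2)+\mathfrak{su}(1,2)$ or $\mathfrak{su}(1,2)+\mathfrak{so}(1,2)$ on $\mathbb C^3\otimes\mathbb C^3$;*
   - *signature $(4,6)$: a special unitary algebra on $S^3\mathbb C^{1,2}$, $S^2\mathbb C^{2,2}$, $\Lambda^2\mathbb C^{1,4}$ or $\Lambda^2\mathbb C^{2,3}$;*
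   - *signature $(4,10)$: $\mathfrak{sp}(1,2)$ on $\Lambda^3_0\mathbb C^6$.*

None of the modules in items 3 and 4 is orthogonal.

*Proof.* Every $X\in\mathfrak m$ exchanges $V^+$ and $V^-$. So its rank is at most $2p$ and its spectrum is symmetric. Hence
$$X\text{ is singular and has at most }p\text{ positive eigenvalues.}\tag{3}$$

**Step 1: $\mathfrak h_{\mathbb C}$ is not simple.**

If $\mathfrak h$ is not simple, $V$ and $S$ factor as tensor products. The factors have signatures $(a,b)$ and $(c,d)$ with $1\le a<b$ and $1\le c<d$. Thus
$$p=ad+bc\ge b+d\ge4,\qquad q-p=(b-a)(d-c)<p^2/4\le\tbinom p2.$$
Thinness forces $p=4$, and both factors have signature $(1,2)$. Each factor algebra is $\mathfrak{so}(1,2)$ or $\mathfrak{su}(1,2)$.

If $\mathfrak h$ is complex simple, identify the two ideals of $\mathfrak h_{\mathbb C}$ by $\theta$. Then $V=U\otimes U$ and $\pm S$ is the flip. With $a=\dim U$, the signature is $(\binom a2,\binom{a+1}2)$, which is thin only for $a\le3$. This gives $\mathfrak{so}(1,3)$ on its natural module or on $S^2_0$, and $\mathfrak{sl}_3\mathbb C$.

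Now let $\mathfrak h_{\mathbb C}$ be simple. Put $m=\dim\mathfrak m$, $k=\dim[\mathfrak m,\mathfrak m]$ and $d=m+k$.

**Step 2: $N\le d$.**

Up to automorphisms, the nontrivial irreducible modules of dimension at most $d$ are the natural modules and those treated below [AVE]. Natural modules give item 1, since $\mathfrak{sp}_{2n}\mathbb R$ and $\mathfrak{so}^*(2n)$ have $p=q$.

*Adjoint modules.* Here $\{p,q\}=\{k,m\}$. Faithfulness of the isotropy representation gives $k\le\binom m2$, and the restricted root decomposition gives $m\le2k$. So thinness forces $p\le4$ and $d\le12$. With $p<q$, this leaves $\mathfrak{so}(1,2)$, $\mathfrak{sl}_3\mathbb R$, $\mathfrak{so}(1,4)$ and $\mathfrak{so}(2,3)$.

*$S^2\mathbb C^n$ $(n\ge3)$ and $\Lambda^2\mathbb C^n$ $(n\ge5)$ for $\mathfrak{sl}_n$.* These are not self-dual, so $\theta$ is inner and $\mathfrak h=\mathfrak{su}(a,b)$, with $a\le b$. The eigenspaces have dimensions $ab$ and $N-ab$. The module $S^2$ with $a=1$ is item 3. In every other case $p\ge n$ for $S^2$, and $p\ge n-1$ for $\Lambda^2$. Then $N<p(p+3)/2$, so $p\le4$. We obtain $S^2\mathbb C^{2,2}$, $\Lambda^2\mathbb C^{1,4}$ and $\Lambda^2\mathbb C^{2,3}$.

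*$\Lambda^2_0\mathbb C^n$ $(n\ge6)$ for $\mathfrak{sp}_n$.* The dimensions are $ab$ and $\binom a2+\binom b2$, one of them reduced by 1, where $a+b=n$ and $a,b\ge2$. So $p\ge n-1\ge5$, and the module is not thin.

*Spin and half-spin modules of $\mathfrak{so}_n$, $7\le n\le14$.* For $\mathfrak{so}(a,b)$, a standard boost has eigenvalues $\pm\frac12$, contradicting (3). The forms $\mathfrak{so}^*$ with $n\ge10$ appear in the next table.

*The remaining modules.* Restriction to the maximal compact subalgebra gives these signatures with $p<q$.

| Module | Signatures |
|---|---|
| $\Lambda^3\mathbb C^6$ | $(6,14),(8,12)$ |
| $\Lambda^3\mathbb C^7$ | $(15,20),(16,19)$ |
| $\Lambda^3\mathbb C^8$ | $(21,35),(25,31),(26,30)$ |
| $\Lambda^3_0\mathbb C^6$ | $(4,10)$ |
| half-spin for $\mathfrak{so}^*(10),\mathfrak{so}^*(12),\mathfrak{so}^*(14)$ | $(6,10),(12,20),(28,36)$ |
| $\mathfrak g_2$ on $\mathbb C^7$ | $(3,4)$ |
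| $\mathfrak f_4$ on $\mathbb C^{26}$ | $(10,16),(12,14)$ |
| $\mathfrak e_6$ on $\mathbb C^{27}$ | $(11,16),(12,15)$ |
| $\mathfrak e_7$ on $\mathbb C^{56}$ | $(24,32)$ |

Only $(4,10)$ and $(3,4)$ are thin.

**Step 3: a Casimir estimate for $N>d$.**

Take bases $X_i$ of $\mathfrak m$ and $Y_j$ of $[\mathfrak m,\mathfrak m]$, orthonormal for $\operatorname{tr}(XY^*)$. The Casimir operator $\sum X_i^2-\sum Y_j^2$ is scalar and has trace $d$. Each $X_i^2$ has trace $\frac12$ on $V^+$. Therefore
$$\frac{pd}{N}=\frac m2+\sum_j\|Y_j|_{V^+}\|^2.$$

The last sum is positive. Otherwise $V^+$ would be annihilated by the maximal compact subalgebra. In an irreducible module, such vectors form a space of dimension at most one, by the Iwasawa decomposition. Also $V=V^++\mathfrak m_{\mathbb C}V^+$, since the right side is invariant. We would get $N\le1+m\le d$.

Put $D=2d/m$. The identity and thinness give
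$$N<Dp,\qquad\text{and}\qquad p\le4\ \text{ or }\ p<2D-3.\tag{4}$$
Since $N>d$, we also have $2p\ge m+1$. Consequently
$$m\le7\qquad\text{or}\qquad m(m-1)<8k.$$
In Cartan's table [He, Chapter X], the only absolutely simple algebras of real rank at least two satisfying this are $\mathfrak{sl}_3\mathbb R$ and $\mathfrak{so}(2,3)$. The closest family is $\mathfrak{so}(2,b)$, where $m(m-1)-8k=2b-8$. It remains to treat these two algebras and those of real rank one.

**Step 4: the remaining algebras.** Throughout, $N>d$, and $\lambda$ is the highest weight of $V$.

*Small cases.*

- For $\mathfrak{sl}_2\mathbb R$ we have $q-p=1$. This gives $S^4$, $S^6$ and $S^8$.
- For $\mathfrak{sl}_3\mathbb R$, (4) gives $8<N\le12$. The two modules of dimension 10 are exchanged by $\theta$, so neither occurs.
- For $\mathfrak{so}(2,3)$, $\mathfrak{sp}(1,2)$ and $\mathfrak f_{4(-20)}$, (4) gives $10<N\le13$, $21<N\le36$ and $52<N\le58$, respectively. There are no such irreducible modules.

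*The algebra $\mathfrak{sp}(1,n)$, $n\ge3$.* Here (4) gives $p\le2n+2$. For a suitable Cartan subalgebra, some $X\in\mathfrak m$ acts on the weight $\mu$ by $\mu_1+\mu_2$.

Since $V$ is neither trivial nor natural, it has the weight $\varepsilon_1+\varepsilon_2$ or $\varepsilon_1+\varepsilon_2+\varepsilon_3$. Their Weyl orbits contain $4n-3$ and $(n-1)(4n-6)$ weights positive on $X$, respectively. Both numbers exceed $2n+2$, contradicting (3).

*The algebra $\mathfrak{so}(1,n)$, $n\ge4$.* Here $D=n+1$ and $p\le2n-2$. By (3), applied to a boost, $\lambda$ has integer coordinates. If $n$ is odd, $\theta$-invariance forces its last coordinate to vanish. So $\lambda$ is a sum of highest weights $\pi_j$ of the modules $\Lambda^j\mathbb C^{n+1}$, with $1\le j\le n/2$. These modules have signatures $(\binom n{j-1},\binom nj)$.

The weight $2\pi_1$ gives $S^2_0\mathbb R^{1,n}$. We claim that $p\ge\binom n2$ in every other case. If $\lambda=\pi_j$, then $N>d$ gives $j\ge3$, and the claim follows.

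Otherwise write $\lambda=\mu+\nu$, where $\mu$ is $2\pi_1$ or some $\pi_j$ with $j\ge2$, and $\nu$ is a nonzero sum of the $\pi_i$. The larger graded part of $V_\mu$ has dimension at least $\binom n2$. Cartan multiplication $V_\mu\otimes V_\nu\to V_\lambda$ respects gradings. It has no zero divisors, because by Borel–Weil it is multiplication of sections on an irreducible variety. Multiplying by a nonzero vector of either parity in $V_\nu$ embeds that larger part in both $V^+$ and $V^-$. This proves the claim.

Now $\binom n2\le2n-2$ forces $n=4$, and (4) gives $10<N<30$. The only weight with integer coordinates in this range is $2\pi_1$.

*The algebra $\mathfrak{su}(1,n)$, $n\ge2$.* Here $p\le2n$. Write $\lambda=\sum_{i=1}^n a_i\omega_i$. Let $\varpi_i$ be the fundamental weights of $\mathfrak{sl}_n$, with $\varpi_0=\varpi_n=0$. By the interlacing rule, the $\mathfrak{sl}_n$-constituents of $V$ have highest weights
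$$\sum_i\bigl(b_i\varpi_{i-1}+(a_i-b_i)\varpi_i\bigr),\qquad 0\le b_i\le a_i.$$
The grading is the parity of $\sum b_i$.

At most one constituent is trivial, and the others have dimension at least $n$. So $V^+$ has at most two constituents. The numbers of even and odd constituents differ by at most one, whence $\prod(a_i+1)\le5$. Up to duality, four cases remain. We use that a nonzero nonfundamental highest weight of $\mathfrak{sl}_n$ gives dimension at least $\binom{n+1}2$, which is at least $2n$ for $n\ge3$.

- Let $\lambda=\omega_i+\omega_j$ with $i<j$. As $V$ is not adjoint, we may assume $j<n$. The two parities contain $\varpi_i+\varpi_j$ and $\varpi_i+\varpi_{j-1}$, respectively. Each contains a second constituent, so $p>2n$.
- Let $\lambda=a\omega_j$ with $a\ge2$ and $1<j<n$. One parity contains $a\varpi_j$ and a second constituent. The other contains $\varpi_{j-1}+(a-1)\varpi_j$, which is not minuscule and has a Weyl orbit of size at least $n(n-1)$. Again $p>2n$.
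- Let $\lambda=\omega_j$. Then $N>d$ forces $3\le j\le n-2$ and $n\ge7$. So $p\ge\binom n2>2n$.
- Let $\lambda=a\omega_1$ with $a\ge3$. The graded parts are the sums of $S^i\mathbb C^n$ over even and over odd $i\le a$. Thus $p\le2n$ only for $n=2$ and $a=3$, which gives $S^3\mathbb C^{1,2}$.

This proves the proposition. ∎

## 5. Proof of Theorem B

### Gluing and congruence

The matrices in $\mathfrak m\cup\{S\}$ are symmetric. So $E$ is an orthogonal sum of minimal invariant graded subspaces, each a trivial line or the space of a block $\mathfrak h_j$.

Each restriction $\mathfrak h\to\mathfrak h_j$ is a $\theta$-equivariant surjection of reductive algebras. It maps the centre onto the centre, and maps the simple ideals outside its kernel bijectively to those of $\mathfrak h_j$. This is the gluing description. Conversely, gluing clearly produces admissible subalgebras.

Suppose an invertible map $T$ commutes with $S$ and conjugates $\mathfrak m$ to $\mathfrak m'$. Then $T^*T$ commutes with $\mathfrak m$, so $T(T^*T)^{-1/2}\in O(p)\times O(q)$ does the same conjugation. Hence congruence is determined by the graded module.

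Cartan involutions of a semisimple algebra are conjugate. For a fixed $\theta$, an irreducible module $E$ has at most two gradings up to isomorphism, namely $\pm S$. Indeed, for any grading $S$ its double is isomorphic to $(E,S)\oplus(E,-S)$. This proves the uniqueness assertions.

Each irreducible module listed in Theorem B carries an invariant form of the stated signature, so it gives a block by Karpelevich–Mostow. The doubles are checked below.

### Blocks with $p<q$

Assume $p\le4$ or $q\ge p(p+1)/2$. If $E_{\mathbb C}$ is irreducible, it is thin and orthogonal. By Proposition 3, the block is $\mathfrak{so}(p,q)$ or belongs to item 2.

Otherwise take $z$ from Lemma 1. It cannot anticommute with $S$, since $p\ne q$. It cannot satisfy $z^2=1$, since $\mathfrak h$ is a block. So $E=\mathbb C^{p',q'}$ with $p=2p'$ and $q=2q'$. Lemma 1 over $\mathbb C$ shows in the same way that this complex module is irreducible.

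We have $p'\le2$ or $q'\ge p'(2p'+1)/2$, so the module is thin. It is not the complexification of a graded real module, as that would decompose $E$. If the block is nonstandard, it therefore belongs to item 3 or 4. There $p'\ge2$ and
$$q'\le\frac{p'(p'+1)}2+1<\frac{p'(2p'+1)}2.$$
Hence $p'=2$ and $E=S^2\mathbb C^{1,2}$, of real signature $(4,8)$.

This proves part 2 for $p<q$. It also proves part 1: the only block of signature $(1,1)$ is standard, and the inequality is strict when $p=q\ge2$.

### Blocks with $p=q\le4$

**Suppose $E$ is reducible under $\mathfrak h$.** For an irreducible submodule $F$, both $F\cap SF$ and $F+SF$ are graded. So $E=F\oplus SF$ is the double of $F$.

This double is a block exactly when $F$ has no nonzero invariant symmetric form. To see this, write such a form as $\langle T\cdot,\cdot\rangle$. Then $T$ anticommutes with $\mathfrak m$, and we may normalize $T^2=1$. The subspace $\{f+STf:f\in F\}$ is proper, graded and invariant. Conversely, a proper nonzero graded submodule is isomorphic to $F$ or $F^*$, and carries the invariant form $\langle S\cdot,\cdot\rangle$.

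The centre of $\mathfrak h$ acts on $F$ by symmetric operators, hence by real scalars. So $\mathfrak h=\mathfrak s$ or $\mathbb R+\mathfrak s$, with $\mathfrak s$ semisimple, without compact ideals, and irreducible on $\mathbb R^p$. The possibilities for $\mathfrak s$ are:

- $p=1$: zero;
- $p=2$: $\mathfrak{sl}_2\mathbb R$;
- $p=3$: $\mathfrak{sl}_3\mathbb R$ and $\mathfrak{so}(1,2)$;
- $p=4$: $\mathfrak{sl}_4\mathbb R$, $\mathfrak{sp}_4\mathbb R$, $\mathfrak{sl}_2\mathbb C$ on $\mathbb C^2$, $\mathfrak{sl}_2\mathbb R$ on $S^3\mathbb R^2$, $\mathfrak{so}(1,3)$ and $\mathfrak{so}(2,2)$.

The orthogonal ones give a block only when the centre is present. The doubles of $\mathfrak{gl}_1\mathbb R$ and $\mathfrak{sl}_2\mathbb R$ are the standard blocks $\mathfrak{so}(1,1)$ and $\mathfrak{su}(1,1)$. The rest are the doubles in Table 3.

**Suppose $E$ is irreducible.** The centre acts by real scalars and anticommutes with $S$, so $\mathfrak h$ is semisimple.

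If $E_{\mathbb C}$ is irreducible and $\mathfrak h\ne\mathfrak{so}(p,p)$, then $\mathfrak h_{\mathbb C}$ is a proper irreducible subalgebra of $\mathfrak{so}_{2p}$. There are none for $p\le3$. For $p=4$ they are spin $\mathfrak{so}_7$, adjoint $\mathfrak{sl}_3$, $\mathfrak{sp}_2+\mathfrak{sp}_4$, and $\mathfrak{sl}_2+\mathfrak{sl}_2$ on $\mathbb C^2\otimes S^3\mathbb C^2$. Their real forms in $\mathfrak{so}(4,4)$ without compact ideals are the first four irreducible entries of signature $(4,4)$.

Otherwise Lemma 1 gives a complex structure. Then $E=\mathbb C^p$ is irreducible and not of real type, and $\mathfrak h$ lies in $\mathfrak{su}(p/2,p/2)$ or $\mathfrak{so}_p\mathbb C$.

In the unitary case $p=4$, because $\mathbb C^{1,1}$ has real type. So $\mathfrak h_{\mathbb C}$ is $\mathfrak{sl}_4$, $\mathfrak{sp}_4$, $\mathfrak{so}_4$ or $\mathfrak{sl}_2$. Excluding compact ideals and real type leaves the standard blocks $\mathfrak{su}(2,2)$ and $\mathfrak{sp}(1,1)$.

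In the orthogonal case $p\ge3$, and for $p=3$ only $\mathfrak{so}_3\mathbb C$ qualifies. For $p=4$, both projections of $\mathfrak h$ to the factors of $\mathfrak{so}_4\mathbb C=\mathfrak{sl}_2\mathbb C+\mathfrak{sl}_2\mathbb C$ are nonzero. So $\mathfrak h$ is the product of its projections or the graph of an isomorphism between them. A graph gives a reducible module or one of real type. The product $\mathfrak{sl}_2\mathbb R+\mathfrak{sl}_2\mathbb R$ also gives real type. This leaves $\mathfrak{so}_4\mathbb C$ and $\mathfrak{sl}_2\mathbb C+\mathfrak{sl}_2\mathbb R$, and completes the proof. ∎
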